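\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\iso}{\operatorname{Iso}}
\newcommand{\der}{\operatorname{Der}}
\newcommand{\inn}{\operatorname{Inn}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Automatic continuity fails for free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
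\subjclass[2020]{03E15, 54H11, 46L10, 46L54, 46L57}

\begin{document}

\begin{abstract}
  We show that the unitary group of a free group factor does not have
  the automatic continuity property. The same holds for every II$_1$
  factor with a generating tuple of free entropy dimension greater than
  one. The discontinuous homomorphisms are built from derivations of
  the factor $M$ into the operators affiliated with
  $M\bar\otimes M^{\op}$, and our main result bounds the dimension of
  the space of such derivations from below by the free entropy
  dimension. As a consequence, the first $L^2$-Betti number of the von
  Neumann algebra $L(\F_n)$, in the sense of Connes and Shlyakhtenko,
  is at least $n-1$. The proof rests on a version of Sard's lemma for
  polynomials whose constants grow only exponentially with the number
  of variables.
\end{abstract}

\maketitle

\section{Introduction}

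For many large groups of isometries, the multiplication alone dictates
the topology. The strongest form of this phenomenon is the
\textit{automatic continuity property}, which a topological group $G$
has if all homomorphisms from $G$ into separable topological groups are
continuous. Ben Yaacov, Berenstein and Melleray \cite{bybm} established
it for the automorphism group of the measure algebra, and Tsankov
\cite{tsankov} for the unitary group $U(\ell_2)$. Sabok \cite{sabok}
proved it for the isometry group of the Urysohn space, by a criterion
that covers all three examples, and asked whether it extends to certain
groups arising from operator algebras, among them the automorphism
group of the hyperfinite II$_1$ factor. A recent account of the subject
is \cite{rosendal.suarez}.

In finite dimensions the situation is the opposite. Thomas
\cite{thomas} and Kallman \cite{kallman} used discontinuous field
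automorphisms to make the groups $U(n)$ act faithfully on a countable
set, and Monod and Thom \cite{monod.thom} have recently obtained such
actions for all connected Lie groups.

The unitary groups of II$_1$ factors lie between $U(n)$ and
$U(\ell_2)$. If $M$ is a II$_1$ factor with separable predual, then
$U(M)$, with the strong topology, is a Polish group. It is the
automorphism group of a metric structure, namely the Hilbert space
$L^2(M)$ with its right $M$-action. The known results place it on the
side of $U(\ell_2)$. The projective unitary group $PU(M)$ is simple as
an abstract group \cite{harpe}. Dowerk and Thom \cite{dowerk.thom}
showed that it has a unique Polish group topology, and that its
homomorphisms into separable groups \textit{with an invariant metric}
are continuous. Dowerk \cite{dowerk} proved strong uncountable
cofinality for these unitary groups. For their algebraic relatives, the
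unit groups of non-discrete irreducible continuous rings, Bernard and
Schneider \cite{bernard.schneider} obtained full automatic continuity.
Whether the restriction on the target in \cite{dowerk.thom} can be
removed was left open. We show that in general it cannot.

\begin{theorem}\label{free}
  Let $2\leq n\leq\infty$ and let $M=L(\F_n)$ be the von Neumann
  algebra of the free group on $n$ generators. Then neither $U(M)$ nor
  $PU(M)$ has the automatic continuity property.
\end{theorem}

The homomorphism that we construct takes values in the isometry group
of a Polish metric space, and it is discontinuous even for the norm
topology on $U(M)$. By a theorem of Uspenskij \cite{uspenskij}, the
metric space can be taken to be the Urysohn space. The next corollary
should be compared with the uniqueness of the Polish topology mentioned
above, and with the uniqueness of the separable group topology on the
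isometry group of the Urysohn sphere \cite{sabok}.

\begin{corollary}\label{topology}
  For $2\leq n\leq\infty$, the group $PU(L(\F_n))$ carries a second
  countable group topology strictly finer than its Polish topology.
\end{corollary}

The obstruction responsible for Theorem \ref{free} is Voiculescu's free
entropy dimension $\delta_0$ \cite{voiculescu}. For a finite tuple $x$
of self-adjoint elements of $M$, we write $\delta_0(x:M)$ for its free
entropy dimension in the presence of $M$. This is at least
$\delta_0(x)$ when $x$ generates $M$. The definitions are recalled in
Section \ref{sec:microstates}.

\begin{theorem}\label{abstract}
  Suppose $M$ is a II$_1$ factor with separable predual and
  $\delta_0(x:M)>1$ for some finite self-adjoint tuple $x$ in $M$. Then
  there are a Polish metric space $Z$ and a homomorphism
  $U(M)\to\iso(Z)$ which is trivial on the scalars and is not norm
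  continuous. In particular, neither $U(M)$ nor $PU(M)$ has the
  automatic continuity property.
\end{theorem}

The hypothesis holds for every free product $Q*L(\F_2)$ in which $Q$ is
Connes embeddable (Section \ref{sec:free}). Many other generating
tuples with $\delta_0>1$ can be found in \cite{bdj}.

Theorem \ref{abstract} will be deduced from a result on derivations.
Write $\A$ for the algebra of operators affiliated with
$M\bar\otimes M^{\op}$, and regard it as an $M$-bimodule by
$a\cdot\xi\cdot b=(a\otimes b^{\op})\xi$. Let $\der(M,\A)$ be the right
$\A$-module of all derivations $M\to\A$, with no continuity required.

\begin{theorem}\label{main}
  Suppose $M$ is a tracial von Neumann algebra and
  $x=(x_1,\ldots,x_n)$ is a self-adjoint tuple in $M$. Then
  $$\dim_\A\big\{(\delta(x_1),\ldots,\delta(x_n)):
  \delta\in\der(M,\A)\big\}\ \geq\ \delta_0(x:M).$$
\end{theorem}

This settles a second problem. Connes and Shlyakhtenko
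\cite{connes.shlyakhtenko} defined $L^2$-Betti numbers
$\beta^{(2)}_k(M)$ of tracial von Neumann algebras, and Thom
\cite{thom} showed that $\beta_1^{(2)}(M)$ is the dimension of
$\der(M,\A)$ modulo the inner derivations. To our knowledge, no von
Neumann algebra with $\beta_1^{(2)}(M)\neq0$ was known. The variant
defined with continuous derivations, studied in
\cite{thom,alekseev.kyed}, is identically zero by a theorem of Popa and
Vaes \cite{popa.vaes}.

\begin{corollary}\label{betti}
  For $M$ and $x$ as in Theorem \ref{main} we have
  $\beta_1^{(2)}(M)\geq\delta_0(x:M)-1$. In particular,
  $$\beta_1^{(2)}(L(\F_n))\geq n-1\qquad\text{for }2\leq n\leq\infty.$$
\end{corollary}

For comparison, Ringrose \cite{ringrose} proved that derivations from a
C*-algebra into a Banach bimodule are always continuous. Discontinuous
derivations on commutative algebras of measurable functions were
constructed, by an extension argument, by Ber, Chilin and Sukochev
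\cite{bcs}.

Theorem \ref{main} has a well-known predecessor in which $M$ is replaced
by the algebra of \textit{polynomials} in $x$. That inequality is due
to Connes and Shlyakhtenko \cite{connes.shlyakhtenko}. Jung
\cite{jung.rank} gave a proof by covering numbers, and there are
refinements in \cite{shlyakhtenko,hjke}. The difficulty in passing to
$M$ is that a derivation on $M$ must respect every polynomial relation
$P(x,y)=0$ between $x$ and arbitrary further elements $y\in M$. The
earlier results bound the size of the space of derivations on the
algebra generated by $x$ and $y$, but they allow all these derivations
to vanish on $x$. What is needed is a form of Sard's lemma: if the
linearized equations restrict the motion of $x$, then the set of
matrices $x$ for which the equations have an approximate solution $y$
is small.

We prove such a statement with constants that are exponential in the
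number of variables (Theorem \ref{sard}), which is the growth that free
entropy can absorb. The use of B\'ezout's inequality and integral
geometry to estimate sets of near-critical values is taken from the
work of Yomdin \cite{yomdin,yomdin.comte}, and selecting points of a
real variety as critical points is a classical device \cite{milnor}. A
rank condition on the linearized equations has unbounded degree, so we
record it by Lagrange multipliers instead. This produces a generating
family in the sense of symplectic geometry \cite{hormander}, and the
estimate reduces to the fact that an isotropic subspace has at most
half the dimension of the ambient space.

Sections \ref{sec:derivations} and \ref{sec:microstates} contain the
necessary material on derivations and on microstates. The Sard lemma is
proved in Section \ref{sec:sard} and Theorem \ref{main} in Section
\ref{sec:extension}. Section \ref{sec:continuity} contains the proof of
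Theorem \ref{abstract}. In Section \ref{sec:free} we verify its
hypothesis for the free group factors, and Section \ref{sec:questions}
lists some questions.

\section{Derivations}\label{sec:derivations}

Throughout, $M$ is a von Neumann algebra with a faithful normal tracial
state $\tau$. We put $N=M\bar\otimes M^{\op}$, denote its trace by
$\tau$ as well, and write $\Tr$ for the trace on $M_r(N)$ with
$\Tr(1)=r$. Let $\A$ be the $*$-algebra of closed densely defined
operators affiliated with $N$. We use the following standard facts.
\begin{itemize}
\item The ring $\A$ is left and right self-injective \cite{berberian}.
  That is, an $\A$-linear map from a submodule of an $\A$-module into
  $\A$ extends to the whole module.
\item There is a dimension function on all $\A$-modules which is
  additive on exact sequences and satisfies $\dim_\A(p\A^n)=\Tr(p)$ for
  every projection $p\in M_n(N)$ \cite[Chapter 8]{lueck}.
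\item The measure topology on $\A$ is given by the complete metric
  $\|\xi-\zeta\|_0$, where
  $$\|\xi\|_0=\inf\{t>0:\tau(1_{(t,\infty)}(|\xi|))\leq t\}$$
  (see \cite{nelson}). It is separable if $M$ has separable predual,
  and $\|v\xi\|_0=\|\xi\|_0$ for every unitary $v\in N$.
\end{itemize}

A \textit{derivation} is a $\C$-linear map $\delta:M\to\A$ such that
$$\delta(ab)=(a\otimes1)\delta(b)+(1\otimes b^{\op})\delta(a).$$
It is \textit{inner} if there is $\xi\in\A$ with
$\delta(a)=(a\otimes1-1\otimes a^{\op})\xi$ for all $a$. The inner
derivations form a submodule $\inn(M,\A)$, which is a quotient of $\A$
and so has dimension at most $1$. For $x\in M_{\sa}^n$, let
$$\V(x)=\{(\delta(x_1),\ldots,\delta(x_n)):\delta\in\der(M,\A)\},$$
viewed as a right module of column vectors.

If $P$ is a noncommutative polynomial and $T$ is one of its variables,
then the free difference quotient $\partial_TP$ is defined, by
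linearity, from its value
$$\partial_Tw=\sum_{w=w_1Tw_2}w_1\otimes w_2^{\op}$$
on monomials $w$.

\begin{definition}\label{def:system}
  A \textit{system over} $x\in M_{\sa}^n$ is a pair $(y,P)$, where
  $y\in M_{\sa}^m$ and $P=(P_1,\ldots,P_r)$ is a tuple of self-adjoint
  polynomials in self-adjoint variables
  $X_1,\ldots,X_n,Y_1,\ldots,Y_m$ with $P(x,y)=0$. Its
  \textit{Jacobians} are the matrices
  $$A=\big(\partial_{X_i}P_l(x,y)\big)_{l,i}\in M_{r\times n}(N),\qquad
  B=\big(\partial_{Y_j}P_l(x,y)\big)_{l,j}\in M_{r\times m}(N).$$
  Let $e\in M_r(N)$ be the projection onto $\ker B^*$, and let
  $q(y,P)\in M_n(N)$ be the right support of $eA$. The
  \textit{rank} of the system is $\rho(y,P)=\Tr q(y,P)$.
\end{definition}

Thus $\rho(y,P)$ measures how many linear conditions on $\delta(x)$
remain after $\delta(y)$ has been eliminated from the linearized
equations. These conditions are the only ones.

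\begin{proposition}\label{restriction}
  Let $q$ be the supremum of the projections $q(y,P)$ over all systems
  over $x$. Then $\V(x)=(1-q)\A^n$ and
  $$\dim_\A\V(x)=n-\sup_{(y,P)}\rho(y,P).$$
\end{proposition}
\begin{proof}
  Two systems can be concatenated. A vector in $\ker B^*$ for one of
  them, padded with zeros, lies in the corresponding kernel for the
  concatenation. Since $q(y,P)$ is the projection onto the closure of
  $A^*(\ker B^*)$, the projections $q(y,P)$ form a directed family.
  Hence $\Tr q=\sup\rho(y,P)$, and only the first assertion needs
  proof.

  If $\delta$ is a derivation and $(y,P)$ is a system, then
  $A\delta(x)+B\delta(y)=0$. As $eB=0$, we get $eA\delta(x)=0$, that
  is, $q(y,P)\delta(x)=0$. So $q\delta(x)=0$.

  Conversely, suppose $\xi\in\A^n$ and $q\xi=0$. Let $\mathcal P$ be
  the free unital $*$-algebra on self-adjoint variables
  $X_1,\ldots,X_n$ and $Y_b$, for $b\in M_{\sa}$. Let $I$ be the kernel
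  of the surjection $\mathcal P\to M$ given by $X_i\mapsto x_i$ and
  $Y_b\mapsto b$. It is spanned by its self-adjoint elements. Let
  $\Phi$ be the free left $\A$-module with a basis indexed by the
  variables. For $P\in\mathcal P$, let $\partial P\in\Phi$ be the
  vector of its difference quotients, evaluated in $N$. Write $\Phi_0$
  for the submodule spanned by the basis vectors of $X_1,\ldots,X_n$,
  identified with the row vectors of length $n$. Write $\Phi_1$ for the
  submodule spanned by $\{\partial P:P\in I\}$.

  An element of $\Phi_0\cap\Phi_1$ involves finitely many polynomials
  and variables. So it has the form $cA$, where $A,B$ are the Jacobians
  of some system $(y,P)$ and $c$ is a row vector over $\A$ with $cB=0$.
  The last equality says that $c=ce$, and therefore
  $$cA\xi=c\,eA\,q(y,P)\,\xi=0.$$
  It follows that there is an $\A$-linear map $\Phi_0+\Phi_1\to\A$
  which vanishes on $\Phi_1$ and sends each $c'\in\Phi_0$ to $c'\xi$.
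  By self-injectivity, it extends to an $\A$-linear map
  $\lambda:\Phi\to\A$. Now $P\mapsto\lambda(\partial P)$ is a
  derivation on $\mathcal P$ which vanishes on $I$. It induces a
  derivation $\delta$ on $M$ with $\delta(x)=\xi$.
\end{proof}

\section{Microstates}\label{sec:microstates}

Write $H_k$ for the real vector space of Hermitian $k\times k$
matrices, which has dimension $k^2$, and $\tr$ for the normalized
trace. We make $H_k^n$ a Euclidean space with the norm
$|h|=(\sum_i\tr h_i^2)^{1/2}$. The operator norm is denoted by
$\|\cdot\|$. For a bounded subset $S$ of a Euclidean space, $K_\eps(S)$
is the least number of open balls of radius $\eps$ that cover $S$. We
say that $S$ is \textit{$\eps$-separated} if distinct points of $S$ are
at distance at least $\eps$.

Let $x\in M_{\sa}^n$. The \textit{microstate space}
$\Gamma_R(x;\ell,\sigma,k)$ consists of all $\hat x\in H_k^n$ such that
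$\|\hat x_i\|\leq R$ for all $i$ and
$|\tr w(\hat x)-\tau(w(x))|<\sigma$ for all monomials $w$ of degree at
most $\ell$. For $y\in M_{\sa}^m$, let $\Gamma_R(x:y;\ell,\sigma,k)$ be
the projection of $\Gamma_R(x,y;\ell,\sigma,k)$ to $H_k^n$.

\begin{definition}
  For finite self-adjoint tuples $x,y$ in $M$, put
  $$\delta_0(x:y)=\sup_R\ \limsup_{\eps\to0}\ \inf_{\ell,\sigma}\
  \limsup_{k\to\infty}\
  \frac{\log K_\eps(\Gamma_R(x:y;\ell,\sigma,k))}{k^2\,|\log\eps|}.$$
  Let $\delta_0(x)$ be this number when $y$ is empty, and let
  $\delta_0(x:M)=\inf_y\delta_0(x:y)$.
\end{definition}

By Jung's covering formula \cite{jung.lemma}, $\delta_0(x)$ is the
modified free entropy dimension of Voiculescu. The expression under the
supremum increases with $R$, so only large $R$ matter. The following
observation goes back to \cite{voiculescu}.

\begin{lemma}\label{presence}
  Suppose $S\subseteq M_{\sa}$ and $x$ together generate $M$. Let $y$
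  be a finite self-adjoint tuple in $M$, and suppose that all elements
  of $x$, $y$ and $S$ have norm less than $R$. For all $\ell,\sigma$
  there are a finite tuple $z$ in $S$ and $\ell',\sigma'$ such that for
  every $k$
  $$\Gamma_R(x:z;\ell',\sigma',k)\subseteq\Gamma_R(x:y;\ell,\sigma,k).$$
  In particular, if $x$ generates $M$, then
  $\delta_0(x:M)=\delta_0(x)$.
\end{lemma}
\begin{proof}
  By the Kaplansky density theorem, there are a finite tuple $z$ in $S$
  and self-adjoint polynomials $g_j$ such that $\|g_j(x,z)\|\leq R$ and
  the moments of $(x,g(x,z))$ of degree at most $\ell$ are within
  $\sigma/2$ of those of $(x,y)$. Let $f:\R\to[-R,R]$ be the nearest
  point map, so that $f(g_j(x,z))=g_j(x,z)$. For a microstate
  $(\hat x,\hat z)$, put $\hat y_j=f(g_j(\hat x,\hat z))$. On any
  bounded interval, $f$ is a uniform limit of polynomials. Hence, for
  suitable $\ell'$ and $\sigma'$, the moments of $(\hat x,\hat y)$ of
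  degree at most $\ell$ are within $\sigma/2$ of those of $(x,g(x,z))$.
  For the last statement take $S=\emptyset$.
\end{proof}

\section{A Sard lemma}\label{sec:sard}

This section involves no operator algebras. We write $\omega_s$ for the
volume of the unit ball of $\R^s$. We will use B\'ezout's inequality in
the following form: a system of $j$ real polynomial equations of degree
at most $d$ in $j$ unknowns has at most $d^j$ solutions at which its
Jacobian matrix is invertible.

The first lemma says that if a polynomial inequality can be solved for
a large set of parameters, then somewhere it has a local solution with
a controlled derivative. The bound does not depend on the coefficients.

\begin{lemma}\label{selection}
  Let $d\geq1$ and $R\geq1$, and let $F:\R^s\times\R^t\to\R^q$ be a
  polynomial map of degree at most $d$, where $s,t\geq1$. Suppose
  $\Omega$ is a measurable subset of $\{u\in\R^s:|u|\leq R\}$ of
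  positive volume, and for every $u\in\Omega$ there is $z\in\R^t$ with
  $|z|\leq R$ and $|F(u,z)|\leq R$. Then there are $u_0\in\R^s$ and a
  smooth map $u\mapsto z(u)\in\R^t$, defined near $u_0$, such that the
  product of the $s$ singular values of the differential of
  $$u\mapsto\big(u,\ z(u),\ F(u,z(u))\big)$$
  at $u_0$ is at most $(40dR)^{s+t+q}\,\omega_s/\vol(\Omega)$.
\end{lemma}
\begin{proof}
  Put $H(u,z)=\frac12\nabla_z(|F(u,z)|^2+|z|^2)$. This is a polynomial
  map of degree at most $2d$. Apply the classical Sard lemma and
  Fubini's theorem to the map $(u,z)\mapsto(u,H(u,z))$. We get
  $b\in\R^t$ with $|b|\leq1$ such that, for almost every $u$, the
  matrix $\partial_zH(u,z)$ is invertible at all solutions $z$ of
  $H(u,z)=b$. Write $G(u,z)=(u,z,F(u,z))$ and let
  $$\Sigma=\{(u,z):H(u,z)=b,\ \partial_zH(u,z)\text{ is invertible},\
  |G(u,z)|<5R\}.$$
  This is a smooth $s$-dimensional manifold, which is locally the graph
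  of a smooth map $u\mapsto z(u)$. For $(u,z)\in\Sigma$, write $J(u,z)$
  for the product of singular values in the statement, computed for
  this local map.

  Let $u\in\Omega$. The function $z\mapsto|F(u,z)|^2+|z-b|^2$ attains
  its minimum, which is at most $R^2+(R+1)^2\leq5R^2$. A minimizer $z$
  satisfies $H(u,z)=b$, as well as $|F(u,z)|\leq\sqrt5R$ and
  $|z|\leq(\sqrt5+1)R$. Thus $|G(u,z)|<5R$. Consequently, the
  projection of $\Sigma$ to $\R^s$ contains almost every point of
  $\Omega$, and the $s$-dimensional volume of $G(\Sigma)$ satisfies
  \begin{equation}\label{eq:lower}
    \vol_s G(\Sigma)=\int_{\R^s}\ \sum_{z:\,(u,z)\in\Sigma}J(u,z)\,du
    \ \geq\ \vol(\Omega)\cdot\inf_\Sigma J.
  \end{equation}

  For an upper bound, let $I$ range over the $s$-element sets of
  coordinates of $\R^{s+t+q}$, and let $G_I$ be the corresponding part
  of $G$. By the Cauchy--Binet formula and the area formula,
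  $$\vol_sG(\Sigma)\leq\sum_I\int_{\R^s}n_I(v)\,dv,$$
  where $n_I(v)$ counts the points of $\Sigma$ at which $G_I=v$ and
  $dG_I$ is invertible on the tangent space of $\Sigma$. That tangent
  space is the kernel of the surjective map $dH$. So each such point is
  a solution of the system $H=b$, $G_I=v$ at which its Jacobian matrix
  is invertible. B\'ezout's inequality gives $n_I(v)\leq(2d)^{s+t}$.
  Moreover, $n_I(v)=0$ if $|v|\geq5R$. Therefore
  $$\vol_sG(\Sigma)\leq2^{s+t+q}(2d)^{s+t}(5R)^s\omega_s
  \leq(20dR)^{s+t+q}\omega_s.$$
  Together with (\ref{eq:lower}), this gives a point of $\Sigma$ at
  which $J$ is at most twice $(20dR)^{s+t+q}\omega_s/\vol(\Omega)$.
\end{proof}

For a generic function $L(x,w)$, the pairs $(x,\nabla_xL)$ taken at the
points where $\nabla_wL=0$ form a Lagrangian manifold, whose dimension
is that of the space of $x$. The next theorem is a quantitative form of
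this fact, valid for all polynomials and for approximate critical
points.

\begin{theorem}\label{sard}
  Let $d\geq1$, $R\geq1$ and $0<\eps<1$. Put $C=4(80dR)^5$ and
  $\gamma=\eps^2/13$. Suppose $X$ and $W$ are Euclidean spaces, with
  $p=\dim X\geq1$ and $D=\dim X+\dim W$, and $L$ is a real polynomial
  of degree at most $d$ on $X\times W$. Let $\Lambda\subseteq X\times X$
  be the set of all pairs $(x,\nabla_xL(x,w))$ such that
  $$|x|\leq R,\quad|w|\leq R,\quad|\nabla_xL(x,w)|\leq R,\quad
  |\nabla_wL(x,w)|\leq\gamma.$$
  Then every $\eps$-separated subset of $\Lambda$ has at most
  $C^D\eps^{-p}$ elements.
\end{theorem}
\begin{proof}
  Suppose that some $\eps$-separated subset has $K>C^D\eps^{-p}$
  elements. Let $\Omega\subseteq X\times X$ be the union of the open
  balls of radius $\eps/2$ around them. These balls are disjoint, so
  $\vol(\Omega)=K(\eps/2)^{2p}\omega_{2p}$.

  Consider variables $u,v\in X\times X$ and $w\in W$, and write
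  $z=(v,w)$. Define $(x,a)\in X\times X$ and $F(u,z)\in X\times W$ by
  \begin{equation}\label{eq:F}
    (x,a)=u-\frac\eps2\,v,\qquad\quad
    \nabla L(x,w)=(a,0)+\gamma F(u,z).
  \end{equation}
  Then $F$ is a polynomial map of degree at most $d$. If $u\in\Omega$,
  we can choose $z$ so that $(x,a)$ is the center of the ball
  containing $u$ and $w$ witnesses that $(x,a)\in\Lambda$. Then
  $|u|\leq2R$, $|z|\leq2R$ and $|F(u,z)|\leq1$. So Lemma
  \ref{selection} applies, with $2R$ in place of $R$, with $s=2p$ and
  with $s+t+q\leq5D$. It yields a smooth map $u\mapsto z(u)$ near a
  point $u_0$ such that the product of the singular values of the
  differential of $(u,v,w,F)$ at $u_0$ is at most
  $$\frac{(80dR)^{5D}}{K(\eps/2)^{2p}}\leq\frac{C^D}{K\eps^{2p}}
  <\eps^{-p}.$$
  From now on we regard $v,w,x,a$ and $F$ as functions of $u$, and take
  all differentials at $u_0$.

  Each of the $2p$ singular values is at least $1$, because the first
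  component of the map is the identity. Hence fewer than $p$ of them
  exceed $1/\eps$. So there is a subspace $E\subseteq X\times X$ with
  $\dim E>p$ such that
  \begin{equation}\label{eq:bounds}
    |dv(\xi)|,\ |dw(\xi)|,\ |dF(\xi)|\ \leq\ |\xi|/\eps
    \qquad\text{for }\xi\in E.
  \end{equation}
  Let $T\xi=(dx(\xi),da(\xi))=\xi-\frac\eps2dv(\xi)$. By
  (\ref{eq:bounds}), we have $|T\xi|\geq|\xi|/2$ on $E$, and so
  $\dim T(E)>p$. Therefore $T(E)$ meets its image under the orthogonal
  map $(x',a')\mapsto(-a',x')$ nontrivially. This gives
  $\xi_1,\xi_2\in E$, of norm at most $2$, such that
  $T\xi_1=(x_1,a_1)$ is a unit vector and
  $T\xi_2=(x_2,a_2)=(-a_1,x_1)$. In particular,
  \begin{equation}\label{eq:form}
    \langle a_2,x_1\rangle-\langle a_1,x_2\rangle=1.
  \end{equation}

  Put $\zeta_i=(x_i,dw(\xi_i))\in X\times W$. Then $|\zeta_i|\leq3/\eps$
  and $|dF(\xi_i)|\leq2/\eps$. Differentiating the second identity in
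  (\ref{eq:F}), we see that the Hessian of $L$ maps $\zeta_i$ to
  $(a_i,0)+\gamma\,dF(\xi_i)$. The Hessian is symmetric, and hence
  $$\langle a_1,x_2\rangle+\gamma\langle dF(\xi_1),\zeta_2\rangle
  =\langle a_2,x_1\rangle+\gamma\langle dF(\xi_2),\zeta_1\rangle.$$
  Combined with (\ref{eq:form}), this gives
  $1\leq12\gamma/\eps^2=12/13$, a contradiction.
\end{proof}

\section{Extending derivations}\label{sec:extension}

Fix $x\in M_{\sa}^n$ and a system $(y,P)$ over $x$, and keep the
notation of Definition \ref{def:system}. Since the $P_l$ are
self-adjoint, $P$ defines a polynomial map $H_k^n\times H_k^m\to H_k^r$.
Write
$$\hat A:H_k^n\to H_k^r,\qquad\hat B:H_k^m\to H_k^r$$
for its partial differentials at a point $(\hat x,\hat y)$, and
$\hat A^*,\hat B^*$ for their adjoints.

Let $M_k\otimes M_k^{\op}$ act on $M_k$ by $(a\otimes b^{\op})h=ahb$.
This is a $*$-representation, and the trace of $a\otimes b^{\op}$ in it
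is $k^2\tr(a)\tr(b)$. The complexifications of $\hat A$ and $\hat B$
are given in this representation by the matrices of difference
quotients of $P$ at $(\hat x,\hat y)$. It follows that if $g$ is a
polynomial in two variables, then
$k^{-2}\Tr g(\hat A\hat A^*,\hat B\hat B^*)$ is a polynomial in the
moments of $(\hat x,\hat y)$. The same polynomial, evaluated at the
moments of $(x,y)$, gives $\Tr g(AA^*,BB^*)$.

\begin{lemma}\label{multipliers}
  Let $\rho<\rho(y,P)$. There is $\kappa>0$ with the following
  property. For all $R$ and $\gamma>0$ there are $\ell,\sigma$ such
  that for every $k$ and every
  $(\hat x,\hat y)\in\Gamma_R(x,y;\ell,\sigma,k)$ we have
  $|P(\hat x,\hat y)|\leq\gamma$, and there is a subspace
  $V\subseteq H_k^r$ with $\dim V\geq\rho k^2$ and
  $$\kappa|c|\leq|\hat A^*c|,\qquad
  |\hat B^*c|\leq\gamma|\hat A^*c|\qquad\text{for all }c\in V.$$
\end{lemma}
\begin{proof}
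  The support of $eAA^*e$ is the left support of $eA$, so it has trace
  $\rho(y,P)$. Choose $\kappa>0$ such that the spectral projection
  $f=1_{(\kappa^2,\infty)}(eAA^*e)$ has trace greater than $\rho$.
  Given $\gamma$, put
  $$S=AA^*-\gamma^{-2}BB^*-\kappa^2\in M_r(N).$$
  Since $f\leq e$, we have $B^*f=0$. Hence
  $\langle S\zeta,\zeta\rangle>0$ for each nonzero $\zeta$ in the range
  of $f$. Thus $f\wedge1_{(-\infty,0]}(S)=0$, which implies that
  $\Tr1_{(0,\infty)}(S)\geq\Tr f>\rho$. Choose a continuous function
  $g:\R\to[0,1]$ which vanishes on $(-\infty,0]$ and satisfies
  $\Tr g(S)>\rho$.

  For a microstate $(\hat x,\hat y)$, consider the symmetric operator
  $$\hat S=\hat A\hat A^*-\gamma^{-2}\hat B\hat B^*-\kappa^2$$
  on $H_k^r$. Its norm is bounded in terms of $P$, $R$, $\gamma$ and
  $\kappa$. Approximating $g$ uniformly by polynomials, we find
  $\ell,\sigma$ such that $k^{-2}\Tr g(\hat S)>\rho$ on
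  $\Gamma_R(x,y;\ell,\sigma,k)$, for every $k$. As $P(x,y)=0$, we can
  also arrange that $|P(\hat x,\hat y)|\leq\gamma$ there. Let $V$ be
  the span of the eigenvectors of $\hat S$ with positive eigenvalues.
  Then $\dim V\geq\Tr g(\hat S)>\rho k^2$, and for $c\in V$ we have
  $$|\hat A^*c|^2\geq\gamma^{-2}|\hat B^*c|^2+\kappa^2|c|^2.$$
  Both inequalities follow.
\end{proof}

\begin{proposition}\label{inequality}
  For every system $(y,P)$ over $x$ we have
  $\delta_0(x:y)\leq n-\rho(y,P)$.
\end{proposition}
\begin{proof}
  Fix $\rho<\rho(y,P)$ and $R\geq1$, and take $\kappa$ from Lemma
  \ref{multipliers}. Let $C$ be the constant of Theorem \ref{sard} for
  a degree $d\geq1$ that exceeds the degrees of all $P_l$, and for the
  radius
  $$R_0=R\sqrt n+R\sqrt m+1/\kappa.$$
  Let $0<\eps<1$ and $\gamma=\eps^2/13$. Take $\ell,\sigma$ given by
  Lemma \ref{multipliers} for $R$ and $\gamma/2$.

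  For any $k$, put $X=H_k^n$ and $W=H_k^m\times H_k^r$, and define
  $$L(\hat x,\hat y,c)=\langle c,P(\hat x,\hat y)\rangle.$$
  This is a real polynomial of degree at most $d$, and
  $$\nabla_{\hat x}L=\hat A^*c,\qquad\nabla_{\hat y}L=\hat B^*c,\qquad
  \nabla_cL=P(\hat x,\hat y).$$
  Let $\Lambda$ be the corresponding set from Theorem \ref{sard}.

  Suppose $\hat x\in\Gamma_R(x:y;\ell,\sigma,k)$. Choose $\hat y$
  witnessing this, and a subspace $V$ as in Lemma \ref{multipliers}.
  The map $\hat A^*$ is injective on $V$, so $\hat A^*V$ has dimension
  at least $\rho k^2$. If $a=\hat A^*c$, with $c\in V$ and $|a|\leq1$,
  then
  $$|c|\leq1/\kappa,\qquad|\hat B^*c|\leq\gamma/2,\qquad
  |P(\hat x,\hat y)|\leq\gamma/2.$$
  Thus $(\hat x,a)\in\Lambda$ for every $a$ in the unit ball of
  $\hat A^*V$. By comparison of volumes, a maximal $\eps$-separated
  subset of this ball has at least $\eps^{-\rho k^2}$ elements.

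  Now let $\hat x$ run through a maximal $\eps$-separated subset of
  $\Gamma_R(x:y;\ell,\sigma,k)$. Such a subset has at least
  $K=K_\eps(\Gamma_R(x:y;\ell,\sigma,k))$ elements. We obtain an
  $\eps$-separated subset of $\Lambda$ with at least
  $K\eps^{-\rho k^2}$ elements. By Theorem \ref{sard},
  $$K\eps^{-\rho k^2}\leq C^{(n+m+r)k^2}\eps^{-nk^2},$$
  and hence, for every $k$,
  $$\frac{\log K}{k^2|\log\eps|}\leq n-\rho+
  \frac{(n+m+r)\log C}{|\log\eps|}.$$
  The constant $C$ does not depend on $\eps$. Letting $\eps\to0$ and
  taking the supremum over $R$, we get $\delta_0(x:y)\leq n-\rho$.
  Since $\rho<\rho(y,P)$ was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  By Proposition \ref{inequality}, every system over $x$ satisfies
  $$\delta_0(x:M)\leq\delta_0(x:y)\leq n-\rho(y,P).$$
  By Proposition \ref{restriction}, the infimum of the right-hand side
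  is $\dim_\A\V(x)$.
\end{proof}

\begin{corollary}\label{noninner}
  We have
  $\dim_\A\big(\der(M,\A)/\inn(M,\A)\big)\geq\delta_0(x:M)-1$.
\end{corollary}
\begin{proof}
  The module $\der(M,\A)$ maps onto $\V(x)$, and $\inn(M,\A)$ has
  dimension at most $1$.
\end{proof}

The left-hand side equals $\beta_1^{(2)}(M)$ by \cite{thom}, so this is
the first assertion of Corollary \ref{betti}.

\section{Automatic continuity}\label{sec:continuity}

A derivation gives rise to an affine action of the unitary group. Below,
$M$ has separable predual and $\iso(\A)$ is the group of isometries of
the Polish metric space $(\A,\|\cdot\|_0)$. With the topology of
pointwise convergence, it is a Polish group. For a derivation $\delta$
and $u\in U(M)$, put
$$\pi(u)=u\otimes(u^*)^{\op},\qquad
c_\delta(u)=(1\otimes(u^*)^{\op})\,\delta(u).$$

\begin{lemma}\label{action}
  The formula $\alpha(u)\xi=\pi(u)\xi+c_\delta(u)$ defines a
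  homomorphism $\alpha:U(M)\to\iso(\A)$ which is trivial on the
  scalars. If $\alpha$ is norm continuous, then $\delta$ is continuous
  from the norm topology to the measure topology.
\end{lemma}
\begin{proof}
  The map $\pi$ is a homomorphism into $U(N)$, and the Leibniz rule
  gives
  \begin{equation}\label{eq:cocycle}
    c_\delta(uv)=c_\delta(u)+\pi(u)c_\delta(v).
  \end{equation}
  So $\alpha$ is an action, and it is isometric because $\|\cdot\|_0$
  is invariant under left multiplication by unitaries. For a scalar $u$
  we have $\pi(u)=1$ and $\delta(u)=0$.

  Suppose $\alpha$ is norm continuous. Then
  $\|\delta(u)\|_0=\|\alpha(u)0\|_0$ tends to $0$ as $\|u-1\|\to0$. A
  self-adjoint contraction $h$ can be written as $(u-u^*)/2i$, where
  $u=(1-h^2)^{1/2}+ih$ is unitary, and $\|u-1\|\to0$ as $\|h\|\to0$.
  Hence $\delta(h)\to0$ in measure as $\|h\|\to0$. By linearity,
  $\delta$ is continuous.
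\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}]
  By Corollary \ref{noninner}, there is a derivation $\delta:M\to\A$
  which is not inner. The theorem of Popa and Vaes \cite{popa.vaes}
  states that every derivation $M\to\A$ which is continuous from the
  norm topology to the measure topology is inner. So $\delta$ is not
  continuous, and the homomorphism $\alpha$ of Lemma \ref{action} is
  not norm continuous. A fortiori it is not strongly continuous.
  Finally, $\alpha$ induces a homomorphism on $PU(M)$, which cannot be
  continuous because its composition with the quotient map is $\alpha$.
\end{proof}

In this situation, the map $g\mapsto(g,\alpha(g))$ embeds $PU(M)$, as an
abstract group, in the Polish group $PU(M)\times\iso(\A)$. The induced
group topology is second countable, and it is strictly finer than the
usual one. Thus Corollary \ref{topology} will follow together with
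Theorem \ref{free}.

\section{The free group factors}\label{sec:free}

For finite $n$, the factor $L(\F_n)$ is generated by a free family
$x=(x_1,\ldots,x_n)$ of standard semicircular elements
\cite{voiculescu.limit}. A tracial von Neumann algebra $Q$ with
separable predual is \textit{Connes embeddable} if every finite tuple of
self-adjoint contractions in $Q$ is the limit in moments, as
$k\to\infty$, of tuples of contractions in $H_k$. The algebras $\C$ and
$L(\F_\infty)$ are examples. The following computation is standard,
and we include it for completeness.

\begin{lemma}\label{semicircular}
  Suppose $Q$ is Connes embeddable, $M=Q*L(\F_n)$ with $n$ finite, and
  $x$ is the semicircular family generating $L(\F_n)$. Then
  $\delta_0(x:M)\geq n$.
\end{lemma}
\begin{proof}
  Fix a finite self-adjoint tuple $y$ in $M$, a number $R\geq3$ greater
  than the norms of its entries, and $\ell,\sigma$. Apply Lemma
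  \ref{presence} with $S$ the set of self-adjoint contractions in $Q$,
  to get $z,\ell',\sigma'$. Choose tuples $\hat z(k)$ of contractions
  in $H_k$ which converge to $z$ in moments.

  Let $\hat x(k)$ be a tuple of $n$ independent GUE matrices, that is, a
  Gaussian vector in $H_k^n$ with covariance $k^{-2}$ times the
  identity. In probability, the operator norms of its entries converge
  to $2$, and $(\hat x(k),\hat z(k))$ converges to $(x,z)$ in moments.
  This is Voiculescu's asymptotic freeness theorem, see
  \cite{voiculescu.limit} and \cite[Chapters 2 and 5]{agz}. So, for
  large $k$, the tuple $\hat x(k)$ belongs to
  $\Gamma_R(x:y;\ell,\sigma,k)$ with probability at least $1/2$.

  Write $p=nk^2$. The density of $\hat x(k)$ is at most
  $(k^2/2\pi)^{p/2}$, and $\omega_p\leq(2\pi\mathrm e/p)^{p/2}$. Hence
  each ball of radius $\eps$ has probability at most
  $(\mathrm e/n)^{p/2}\eps^p\leq(2\eps)^p$. For large $k$ we therefore
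  have
  $$K_\eps(\Gamma_R(x:y;\ell,\sigma,k))\geq\tfrac12(2\eps)^{-nk^2},$$
  and so $\delta_0(x:y)\geq n$.
\end{proof}

\begin{corollary}\label{prescribe}
  In the setting of Lemma \ref{semicircular}, for any
  $\xi_1,\ldots,\xi_n\in\A$ there is a derivation $\delta:M\to\A$ with
  $\delta(x_i)=\xi_i$ for all $i\leq n$.
\end{corollary}
\begin{proof}
  By Theorem \ref{main}, $\dim_\A\V(x)=n$. So the projection $q$ of
  Proposition \ref{restriction} is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free} and Corollaries \ref{topology}
  and \ref{betti}]
  For finite $n\geq2$, apply Lemma \ref{semicircular} with $Q=\C$. For
  $L(\F_\infty)$, apply it with $Q=L(\F_\infty)$ and any finite $n$.
  The results now follow from Theorem \ref{abstract}, the remark after
  its proof, and Corollary \ref{noninner}.
\end{proof}

For these factors, the discontinuity can also be seen directly, without
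appeal to \cite{popa.vaes}. The argument is a simple instance of the
growth of derivations along long words, which underlies that paper.

\begin{proposition}
  In the setting of Lemma \ref{semicircular}, with $n\geq2$, there are
  a derivation $\delta:M\to\A$ and unitaries $w_j\in M$ such that
  $\delta(j^{-1/2}w_j)$ does not tend to $0$ in measure.
\end{proposition}
\begin{proof}
  Choose Haar unitaries $a\in W^*(x_1)$ and $b\in W^*(x_2)$. They
  generate a free group, on which $\tau$ vanishes away from the
  identity. Since $a$ commutes with $x_1$, every derivation satisfies
  $$(x_1\otimes1-1\otimes x_1^{\op})\,\delta(a)
  =(a\otimes1-1\otimes a^{\op})\,\delta(x_1).$$
  The two operators in parentheses are injective, as $x_1$ and $a$ have
  no eigenvalues, and hence they are invertible in $\A$. The same holds
  for $b$ and $x_2$. By Corollary \ref{prescribe}, we can therefore
  choose $\delta$ with $c_\delta(a)=1$ and $c_\delta(b)=0$.

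  Let $w_0=1$ and $w_j=(ab)(ab^2)\cdots(ab^j)$. By (\ref{eq:cocycle}),
  $c_\delta(w_j)=\sum_{i<j}\pi(w_i)$. The group elements
  $w_i^{-1}w_l$, for $i\neq l$, are nontrivial and pairwise distinct.
  So the operator $T=|\delta(w_j)|^2=|c_\delta(w_j)|^2$ satisfies
  $$\tau(T)=j,\qquad\tau(T^2)=j^2+j(j-1)\leq2j^2.$$
  By the Paley--Zygmund inequality,
  $\tau(1_{[j/2,\infty)}(T))\geq1/8$ for every $j\geq1$.
\end{proof}

\section{Questions}\label{sec:questions}

Corollary \ref{betti} gives only a lower bound.

\begin{question}
  What is the value of $\beta_1^{(2)}(L(\F_2))$?
\end{question}

Our method requires free entropy dimension greater than one, and so it
says nothing about factors such as the hyperfinite one. It also does
not apply directly to automorphism groups, since we do not know how to
choose the derivations compatibly with outer automorphisms.

\begin{question}
  Does the group of automorphisms of $L(\F_2)$ have the automatic
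  continuity property?
\end{question}

By the proof of Theorem \ref{abstract}, a non-inner derivation
$M\to\A$ is all that is needed for automatic continuity to fail.

\begin{question}
  Suppose $M$ is a II$_1$ factor with separable predual and every
  derivation $M\to\A$ is inner. Does $U(M)$ have the automatic
  continuity property?
\end{question}

\end{document}
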